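# Compact Kähler manifolds that no chain of deformations and bimeromorphic maps makes projective

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ we construct a simply connected compact Kähler $n$-fold that cannot be joined to a projective manifold by any finite chain of deformations and bimeromorphic maps. The intermediate manifolds may be arbitrary compact complex manifolds. This answers a question from Huybrechts' Bourbaki report on the Kodaira problem. It also lowers to five the dimension in which the bimeromorphic Kodaira problem is known to fail. The construction, over the Eisenstein integers, resembles the Salem-polynomial method of McMullen and Oguiso.

## 1. Introduction

All manifolds are connected. A *family* is a proper holomorphic submersion with connected base and fibres. Let $\approx$ be the equivalence relation on compact complex manifolds generated by being bimeromorphic and by being fibres of one family.

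### Previous results

Every compact Kähler manifold of dimension at most three deforms to a projective manifold, by Kodaira for surfaces and Lin [Li] for threefolds. Voisin [V2] gave counterexamples in every dimension $\ge4$, and Oguiso [O1] gave further ones.

Voisin's first examples are bimeromorphic to manifolds that do deform to projective ones. Buchdahl, Campana and Yau therefore asked:

**Question 1.** Does every compact Kähler manifold have a smooth bimeromorphic model that deforms to a projective manifold?

Voisin [V3] found counterexamples in every even dimension $\ge10$. No smooth model of them has the homotopy type of a projective manifold. (Her introduction says $\ge8$, but the construction has dimension $2r+2$ with $r\ge4$; see also [GS].) Graf–Schwald [GS] treated a singular model of these examples, and Voisin [V4] treated singular specializations.

These results do not allow one to deform, then modify, then deform again. In the closing comments of his Bourbaki report, Huybrechts [Hu] asked:

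**Question 2.** Is every compact Kähler manifold $\approx$-equivalent to a projective manifold?

To my knowledge Question 2 has remained open, and no counterexample to Question 1 of dimension smaller than Voisin's was known.

### The new result

**Theorem.** *For every $n\ge5$ there is a simply connected compact Kähler manifold $X_n$ of dimension $n$ such that no compact complex manifold $X\approx X_n$ is projective, or even Moishezon.*

*More precisely, there is a complex torus $T$ of dimension $n-2$ and algebraic dimension zero, with an action of $G=\mathbb Z/3$, such that every $X\approx X_n$ lies in Fujiki's class $\mathcal C$ and maps holomorphically onto $T/G$.*

So both questions have a negative answer in every dimension $\ge5$. Dimension four is the only case left open. Unlike [V3], the theorem makes no assertion about homotopy types.

### The method

The manifold $X_n$ is a $\mathbb P^2$-bundle over a resolution of $T/G$.

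The construction of $T$ resembles that of Oguiso's paper [O2], which builds on [Mc] and [GM]. There one prescribes a Salem polynomial, realizes it on a lattice, and defines the period by singling out a root on the unit circle. The resulting manifold has algebraic dimension zero, yet has a nonzero Néron–Severi group fixed by the automorphism. Unwanted relations are excluded by Galois conjugation among the roots.

Our torus has a similar description over $\mathbb Z[e^{2\pi i/3}]$. Then $G$ and two Néron–Severi classes determine the Salem automorphism, and hence the period. The main work is to show that these data survive every step of a chain.

Several ideas are borrowed:

- Projectivized sums of line bundles on tori appear in [DEP] and [V3]. The examples of [DEP], which have no group action, do deform to projective manifolds.
- The use of the Bando–Siu theorem on tori comes from [V1] and [Ve].
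- The use of closed 1-forms to control large deformations comes from [Ca].

### Quoted results

**(Q1)** [BS, Cor. 3]. Let $S$ be an $\omega$-stable reflexive sheaf of rank $r$ on a compact Kähler $m$-fold. Then $(2rc_2(S)-(r-1)c_1(S)^2)\,\omega^{m-2}\ge0$. If equality holds, $S$ is locally free and has a projectively flat Hermitian metric.

**(Q2)** [Ra, Thm. 2.1], [KM, Prop. 11.4]. Let $f:X\to B$ be a map of compact complex spaces with $f_*\mathcal O_X=\mathcal O_B$ and $R^1f_*\mathcal O_X=0$. Every germ of deformation of $X$ extends to a deformation of $f$, with target a flat deformation of $B$.

**(Q3)** [Sc]. Isolated quotient singularities of dimension $\ge3$ are rigid.

**(Q4)** [Ko]. A compact submanifold of a fibre of a family deforms to the nearby fibres if its normal bundle in that fibre has $H^1=0$.

**(Q5)** [Si], also Trautmann and Frisch–Guenot. A reflexive coherent sheaf on the complement of an analytic set of codimension $\ge3$ in a normal complex space has coherent direct image.

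We also use standard facts, including equivariant resolution, the Reid–Tai criterion, the negativity lemma, and quasi-unipotence of local monodromy. The last of these needs no Kähler hypothesis. Throughout, $\Delta$ is a disc and $m=n-2\ge3$.

## 2. The torus

Put $\zeta=e^{2\pi i/3}$ and $G=\langle\zeta\rangle$.

**Lemma 2.1.** *There is a monic $P\in\mathbb Z[\zeta][x]$ of degree $m$ with $P(x)=x^m\overline P(1/x)$, with Galois group $S_m$ over $\mathbb Q(\zeta)$, and with exactly $m-2$ roots on the unit circle.*

*Proof.* Take three large primes $\equiv1\pmod 3$ and one prime ideal of $\mathbb Z[\zeta]$ above each. Over the three residue fields choose squarefree monic polynomials with constant term $1$, of factorization types $(m)$, $(m-1,1)$ and $(2,1,\dots,1)$.

The symmetry condition on the coefficients is $c_{m-j}=\bar c_j$. The primes split, so the Chinese remainder theorem gives a monic $P_0$ with this symmetry and these reductions. Any monic polynomial with these reductions has Galois group $S_m$.

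Let $P=P_0+k(x^{m-1}+x)$, where $k$ is a large multiple of the three primes. As $k\to\infty$, one root tends to $0$, one tends to $\infty$, and the others tend to the simple roots of $x^{m-2}+1$. These last $m-2$ roots lie on the circle, because the set of roots is stable under $x\mapsto1/\bar x$. ∎

For $m=3$ one can take $P=x^3+2\sqrt{-3}\,x^2-2\sqrt{-3}\,x+1$.

Number the roots so that $u_2=1/\bar u_1$ and $|u_j|=1$ for $j\ge3$. Put
$$K=\mathbb Q(\zeta)[u]/(P(u)),\qquad \Lambda=\mathbb Z[\zeta,u],\qquad\theta=u+u^{-1}.$$
The $2m$ complex embeddings of $K$ are
$$\tau_j:(\zeta,u)\mapsto(\zeta,u_j),\qquad \tau_j':(\zeta,u)\mapsto(\bar\zeta,u_j^{-1}).$$
We have $\bar\tau_1=\tau_2'$, $\bar\tau_2=\tau_1'$, and $\bar\tau_j=\tau'_j$ for $j\ge3$. The group $S_m$ permutes the $\tau_j$ and the $\tau_j'$ simultaneously.

The numbers $\theta_j=u_j+u_j^{-1}$ are distinct. Otherwise they would all be equal by Galois conjugation, which is impossible for $m\ge3$. Hence $K=\mathbb Q(\zeta,\theta)$.

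Put $b=2$ if $m\equiv2\pmod3$, and $b=1$ otherwise. Put $a=m-b$. Then $a>b\ge1$ and $a\not\equiv b\pmod 3$. Give $\Lambda\otimes\mathbb R$ the complex coordinates
$$z_j=\tau_j\quad(j\le a),\qquad z_j=\tau_j'\quad(j>a).$$
Define
$$T=(\Lambda\otimes\mathbb R)/\Lambda,\qquad p:T\to B=T/G .$$
The generator $\zeta$ multiplies $z_1,\dots,z_a$ by $\zeta$ and the other coordinates by $\zeta^{-1}$. So $B$ has isolated quotient singularities, and $H^1(T,\mathbb Q)^G=0$.

We identify cohomology classes on $T$ with constant forms. Put $e_j=\tau_j\wedge\tau_j'$, so that
$$e_1=dz_1\wedge d\bar z_2,\qquad e_2=dz_2\wedge d\bar z_1,\qquad e_j=\pm dz_j\wedge d\bar z_j\quad(j\ge3).$$
These forms are fixed by $G$ and by the automorphism $u$. The classes
$$\ell_1=\sqrt{-3}\sum_j e_j,\qquad \ell_\theta=\sqrt{-3}\sum_j\theta_je_j$$
are Galois invariant, so they lie in $N=\mathrm{NS}(T)_{\mathbb Q}$. The form $\ell_1$ is nondegenerate, and $\ell_\theta(x,y)=\ell_1(\theta x,y)$.

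**Lemma 2.2.** *Only finitely many $G$-invariant complex structures $J$ on $\Lambda\otimes\mathbb R$ make both $\ell_1$ and $\ell_\theta$ of type $(1,1)$.*

*Proof.* We have $\ell_1(\theta Jx,Jy)=\ell_1(\theta x,y)=\ell_1(J\theta x,Jy)$. So $J$ commutes with $\theta$ and $\zeta$, hence with $K$. It is therefore multiplication by a square root of $-1$ in $K\otimes\mathbb R\cong\mathbb C^m$. ∎

**Lemma 2.3.** *Let $\gamma\in H^{2r}(T,\mathbb Q)$ be a Hodge class, with $0<r<m$.*

(a) *We have $\gamma=\sum_{|I|=r}c_Ie_I$, where $e_I=\bigwedge_{j\in I}e_j$. If one $c_I$ vanishes, then $\gamma=0$.*

(b) *If $\gamma\,\omega^{m-r}\ge0$ for all Kähler classes $\omega$, then $\gamma=0$.*

*Proof.* (a) Expand $\gamma$ in exterior monomials in the $\tau_j$ and $\tau'_j$. The set of monomials that occur is $S_m$-stable, and each of them has type $(r,r)$.

For such a monomial, let $\epsilon_j$ be the exponent of $\tau_j$ minus that of $\tau_j'$. Then $\sum_{j\le a}\epsilon_j=\sum_{j>a}\epsilon_j$, and this remains true after any permutation of the indices. So all $\epsilon_j$ are equal, and they vanish because $a\ne b$. The last assertion holds because $S_m$ is transitive on the sets $I$.

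(b) Let $\omega$ tend to a semipositive form whose kernel is a given complex $r$-plane. This shows that $\gamma$ is nonnegative on every such plane.

Put $I'=\{3,\dots,r+1\}$. Take the plane spanned by $(1,w,0,\dots,0)$ and the coordinate vectors indexed by $I'$. On it, $\gamma$ is a fixed nonzero multiple of
$$c_{\{1\}\cup I'}\,\bar w+c_{\{2\}\cup I'}\,w$$
times the coordinate volume form. This expression is odd in $w$, so it vanishes identically. Now apply (a). ∎

Apply (b) to classes of subvarieties. It follows that **every proper analytic subset of $T$ or $B$ is finite**. In particular $T$ is simple and has algebraic dimension zero. Every holomorphic map from a connected projective variety to $T$ or $B$ is constant.

## 3. Slopes of sheaves on $T$

Call a nonzero reflexive sheaf $S$ on $T$ *irreducible* if it has no subsheaf of rank strictly between $0$ and $\operatorname{rk}S$. Write $\mu(S)=c_1(S)/\operatorname{rk}S\in N$. Let $[k]$ denote multiplication by $k$ on $T$.

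**Lemma 3.1.** *An irreducible sheaf $S$ is locally free. If $\operatorname{rk}S$ divides $k>0$, then $[k]^*S$ is a direct sum of line bundles of class $k^2\mu(S)$. Every reflexive sheaf on $T$ is a successive extension of irreducible bundles.*

*Proof.* The sheaf $S$ is stable for every Kähler class. By (Q1) and Lemma 2.3(b), it is a projectively flat Hermitian bundle. The class $k^2\mu(S)$ is integral, so $[k]^*S$ is a line bundle tensored with a unitary flat bundle. The latter splits into line bundles because $\pi_1(T)$ is abelian.

Let $E$ be reflexive, and let $S\subset E$ be a saturated subsheaf of minimal positive rank. Then $S$ is irreducible. Put $Q=E/S$. The sheaf $Q^{\vee\vee}/Q$ has finite support, and its stalk at $x$ is the local cohomology module $H^1_x(Q)$. This vanishes because $H^1_x(E)=0$ and, as $m\ge3$, $H^2_x(S)=0$. So $Q$ is reflexive, and we conclude by induction on the rank. ∎

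Coherent sheaves on $T$ modulo torsion sheaves form an abelian category of finite length. Its simple objects are the irreducible bundles. For a coherent sheaf $E$, let $\operatorname{sl}(E)\subset N$ be the set of *slopes* $\mu(S)$ of its Jordan–Hölder factors. Put
$$A(E)=\operatorname{span}_{\mathbb Q}\{\alpha-\beta:\alpha,\beta\in\operatorname{sl}(E)\}.$$
The following facts are immediate from Lemma 3.1.

- A generically injective map $E\to E'$ gives $\operatorname{sl}(E)\subset\operatorname{sl}(E')$.
- $\operatorname{sl}([k]^*E)=k^2\operatorname{sl}(E)$ and $\operatorname{sl}(E\otimes E')=\operatorname{sl}(E)+\operatorname{sl}(E')$.
- Each slope of $\bigwedge^jE$ is a sum of $j$ slopes of $E$.
- If $E$ has positive rank, $\mu(E)$ is a rational convex combination of its slopes.

**Lemma 3.2.** *Let $\mathcal T\to\Delta$ be a family of tori with $T_0=T$, and let $\mathcal E$ be a reflexive sheaf on $\mathcal T$. After shrinking $\Delta$ around $0$, the sheaf $\mathcal E$ is locally free. It has a filtration by subbundles whose graded pieces $\mathcal G_i$ satisfy $\{\mu(\mathcal G_i|_{T_0})\}=\operatorname{sl}(\mathcal E_0)$.*

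*In particular, every slope of $\mathcal E_0$ remains of type $(1,1)$ on $T_t$.*

*Proof.* Let $M$ be the stalk of $\mathcal E$ at $x\in T_0$, and put $M_0=M/tM$. The module $M_0$ is torsion free over $\mathcal O_{T,x}$. By Lemmas 3.1 and 2.3, its reflexive hull is free and $M_0^{\vee\vee}/M_0$ has finite length. Hence $H^2_x(M_0)=0$, and $t$ acts surjectively on $H^2_x(M)$.

The module $H^2_x(M)$ is dual to $\operatorname{Ext}^{m-1}(M,\mathcal O_{\mathcal T,x})$. Since $M$ is reflexive, this has support of codimension $\ge m+1$, so it has finite length. Thus $H^2_x(M)=0$ by Nakayama's lemma. As $H^1_x(M)=0$, we get $M_0^{\vee\vee}/M_0=H^1_x(M_0)=0$. So $M_0$ is free, and therefore so is $M$.

For $\ell\in N$, let $\lambda(\ell)\in\mathbb R$ be the coefficient of $i\,dz_3\wedge d\bar z_3$. By Lemma 2.3(a), $\lambda$ is injective. The same lemma shows that the Hermitian form of any $\ell\neq0$ is nondegenerate and has an orthogonal summand of signature $(1,1)$ in the variables $z_1,z_2$.

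If $\lambda(\ell)<0$, this form has at least two negative eigenvalues. By the index theorem for tori, a line bundle with such a class has $H^1=0$. Pulling back by $[k]$ gives, for irreducible $S$ and $S'$,
$$H^1(T,S^\vee\otimes S')=0\qquad\text{whenever }\lambda(\mu(S'))<\lambda(\mu(S)).$$

We can therefore reorder the factors of $\mathcal E_0$ so that those with the largest value of $\lambda\circ\mu$ form a subbundle $E'$. These factors all have the same slope, and $H^1(\mathcal Hom(E',\mathcal E_0/E'))=0$. Apply (Q4) to the corresponding section of the Grassmann bundle. It shows that $E'$ extends to a subbundle $\mathcal E'\subset\mathcal E$. Continue with $\mathcal E/\mathcal E'$. ∎

**Lemma 3.3.** *Let $\mathcal E$ be reflexive on $T\times\Delta$. If $\ell_1,\ell_\theta\in A(\mathcal E_t)$ for uncountably many $t$, then this holds for all $t\in\Delta$.*

*Proof.* By Lemma 3.2, $\mathcal E$ is locally free. For each $t$, some $[k]^*\mathcal E_t$ is a successive extension of line bundles, say of classes $\alpha_1,\dots,\alpha_r$ in order. The same data $(k,\alpha_1,\dots,\alpha_r)$ occur for uncountably many of the given $t$. Fix these data. The span of the $\alpha_i-\alpha_j$ contains $\ell_1$ and $\ell_\theta$.

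Put $s_j=\alpha_1+\dots+\alpha_j$. The set
$$\Big\{(t,L)\in\Delta\times\operatorname{Pic}^{s_j}(T):\operatorname{Hom}\big(L,\textstyle\bigwedge^j[k]^*\mathcal E_t\big)\ne0\Big\}$$
is analytic and proper over $\Delta$. Its image is uncountable, hence equal to $\Delta$.

So for every $t$, the class $s_j$ is a sum of $j$ slopes of $[k]^*\mathcal E_t$. Then $\alpha_j=s_j-s_{j-1}$ is an affine combination of those slopes. Hence every $\alpha_i-\alpha_j$ lies in $A(\mathcal E_t)$. ∎

## 4. A class of manifolds

Let $f:X\to B$ be a surjective holomorphic map from a compact complex manifold. A *good fibre* is a fibre over a smooth point of $B$ that is a regular value. All but finitely many fibres are good.

For a line bundle $M$ on $X$, put $A_f(M)=A(p^*f_*M)$. Call $M$ *$f$-big* if $\operatorname{rk}f_*M^j\ge\varepsilon j^2$ for some $\varepsilon>0$ and all $j\gg0$.

**Definition.** A compact complex $n$-fold $X$ belongs to $\mathcal F$ if it has

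1. a surjective holomorphic map $f:X\to B$ whose good fibres are connected rational surfaces, and
2. an $f$-big line bundle $M$ with $\ell_1,\ell_\theta\in A_f(M)$.

No member of $\mathcal F$ is Moishezon, since $B$ is not. We shall prove that $\mathcal F$ is closed under $\approx$.

**The example.** Taking norms of line bundles on $T$ shows that every class in $N^G$ has a positive multiple of the form $p^*c_1(L)$, with $L\in\operatorname{Pic}B$. Choose such bundles $L_1$ and $L_\theta$ for $\ell_1$ and $\ell_\theta$. Let $\sigma:\widehat B\to B$ be a resolution that is a projective morphism, and set
$$X_n=\mathbb P_{\widehat B}(\mathcal O\oplus\sigma^*L_1\oplus\sigma^*L_\theta).$$
This manifold is Kähler, being projective over the compact Kähler space $B$. The tautological bundle $M$ has $f_*M=\mathcal O\oplus L_1\oplus L_\theta$, so $X_n\in\mathcal F$.

The group $\Lambda\rtimes G$ is generated by the maps $x\mapsto\zeta x+y$ with $y\in\Lambda$, and each of them has a fixed point. So $\pi_1(B)=1$ by [Ar]. Resolving quotient singularities does not change $\pi_1$ [Kl, Thm. 7.8]. Hence $X_n$ is simply connected.

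**Proposition 4.1.** *The class $\mathcal F$ is closed under bimeromorphic equivalence.*

*Proof.* Let $X'$ be bimeromorphic to $X\in\mathcal F$. Choose a sequence of blow-ups $\nu':X''\to X'$ with a bimeromorphic morphism $\nu:X''\to X$. The fibres of $\nu'$ are connected and projective, so $f\nu$ contracts them. Hence $f\nu=f'\nu'$ for a holomorphic map $f':X'\to B$, whose good fibres are rational.

The line bundle $M'=(\nu'_*\nu^*M)^{\vee\vee}$ satisfies $f_*M^j\subset f'_*M'^j$ for all $j\geq1$. So it satisfies condition 2. ∎

Given $f:X\to B$, let $\widetilde X$ be a $G$-equivariant resolution of the main component of $X\times_BT$. We identify $H^*(B,\mathbb Q)$ with $H^*(T,\mathbb Q)^G$. Integrals over $X$ involving classes $f^*\xi$ can be computed with forms on $\widetilde X$.

**Lemma 4.2.** *Let $X\in\mathcal F$.*

(a) *The manifolds $X$ and $\widetilde X$ lie in class $\mathcal C$.*

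(b) *We have $H^1(\widetilde X,\mathbb Q)=H^1(T,\mathbb Q)$, $\;b_1(X)=0$, and $Rf_*\mathcal O_X=\mathcal O_B$.*

(c) *There is a line bundle $H$ on $X$ with $\ell_1,\ell_\theta\in A_f(H)$ that is ample and has no higher cohomology on some good fibre, and whose class $h$ satisfies*
$$\int_Xh^3f^*\xi=0\qquad\text{for all }\xi\in H^{2m-2}(B,\mathbb C).\tag{1}$$

*Proof.* (a) For suitable large $j$, the manifold $X$ is bimeromorphic to its image in $\mathbb P(f_*M^j)$. So there is a bimeromorphic morphism $\nu:X'\to X$ with $X'$ smooth and projective over $B$. Likewise $\widetilde X$ is bimeromorphic to a manifold projective over $T$.

(b) Rational surfaces have no holomorphic forms of positive degree. So every holomorphic form on $\widetilde X$ descends to $T$ minus a finite set, and then extends to $T$. By Hodge theory, $H^1(\widetilde X,\mathbb Q)=H^1(T,\mathbb Q)$ and $H^i(\widetilde X,\mathcal O)=H^i(T,\mathcal O)$.

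The composite
$$H^i(B,\mathcal O)\to H^i(X,\mathcal O)\hookrightarrow H^i(\widetilde X,\mathcal O)^G$$
is thus bijective, and so is its first arrow. In particular $b_1(X)=0$. For $i>0$ the sheaves $R^if_*\mathcal O_X$ have finite support, so the Leray sequence now forces them to vanish. Finally $f_*\mathcal O_X=\mathcal O_B$, because $B$ is normal and the good fibres are connected.

(c) Let $H'$ be a line bundle on $X'$ that is ample over $B$, and put $H=(\nu_*H')^{\vee\vee}$. On a general fibre $F$, the class of $H$ is the push-forward of an ample class under a birational morphism of smooth surfaces. It is ample by Nakai's criterion.

Put $d=h^2\cdot F>0$. Define $\beta\in H^2(B,\mathbb Q)$ by
$$\int_Xh^3f^*\xi=3d\int_B\beta\xi\qquad\text{for all }\xi\in H^{2m-2}(B,\mathbb C).$$
The left side vanishes for $\xi$ of type $(m,m-2)$, so $\beta\in N^G$. Choose $L\in\operatorname{Pic}B$ of class $k\beta$ with $k>0$. Replacing $H$ by $H^k\otimes f^*L^{-1}$ gives (1).

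Now replace $H$ by a high power, so that it has no higher cohomology on $F$ and $f_*(H\otimes M^{-1})$ has positive rank. Let $S$ be an irreducible subsheaf of the reflexive hull of $p^*f_*(H\otimes M^{-1})$. Multiplication of sections gives a generically injective map
$$p^*f_*M\to S^\vee\otimes(p^*f_*H)^{\vee\vee}.$$
Hence $A_f(M)\subset A_f(H)$. ∎

## 5. Small deformations

We first record a consequence of base change. Let $\mathcal X\to\Delta$ be a family, and let $\mathcal T\to\Delta$ be a $G$-equivariant family of tori. Let $\Psi:\mathcal X\to\mathcal T/G$ be a surjection over $\Delta$, with restrictions $f_t:X_t\to B_t=T_t/G$. We also write $p$ for the map $\mathcal T\to\mathcal T/G$. For a line bundle $\mathcal H$ on $\mathcal X$, with restrictions $H_t$, put
$$\mathcal E=(p^*\Psi_*\mathcal H)^{\vee\vee}.$$
The sheaf $\Psi_*\mathcal H$ is torsion free, so it is locally free at a general point of each $B_t$. Its restriction to $B_t$ injects into $f_{t*}H_t$. Whenever $T_t=T$, we therefore have
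$$A(\mathcal E_t)\subset A_{f_t}(H_t).\tag{2}$$
Equality holds if $H_t$ has no higher cohomology on some good fibre of $f_t$.

**Proposition 5.1.** *Let $\pi:\mathcal X\to\Delta$ be a family with $X_0\in\mathcal F$. After shrinking $\Delta$ around $0$, there are a surjection $\Psi:\mathcal X\to B\times\Delta$ over $\Delta$ and a line bundle $\mathcal H$ on $\mathcal X$ such that:*

(i) *$R\Psi_*\mathcal O_{\mathcal X}=\mathcal O_{B\times\Delta}$;*

(ii) *for each $t$, the good fibres of $f_t$ are rational surfaces, and $H_t$ is ample on one of them;*

(iii) *$\ell_1,\ell_\theta\in A(\mathcal E_t)$ for each $t$.*

*In particular all nearby fibres $X_t$ lie in $\mathcal F$.*

*Proof.* **The base deforms.** By Lemma 4.2(b) and (Q2), $f$ extends to a map $\Psi:\mathcal X\to\mathcal B$, where $\mathcal B$ is a flat deformation of $B$. By (Q3), $\mathcal B$ is a product near each singular point of $B$.

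So $\mathcal B$ is topologically a product, and the étale $G$-cover of $B_{\rm reg}$ extends to $\mathcal B_{\rm reg}$. The local product charts complete this cover to a family $\mathcal T\to\Delta$ with $T_0=T$ and $\mathcal B=\mathcal T/G$. Small deformations of tori are tori.

The map $\Psi$ is a submersion near a good fibre of $f$. Hence each $f_t$ is surjective, and its good fibres are rational, since rationality of compact complex surfaces is invariant under deformation.

Lemma 4.2(b) and Nakayama's lemma give $R\Psi_*\mathcal O=\mathcal O_{\mathcal B}$ and $Rf_{t*}\mathcal O=\mathcal O_{B_t}$ near $t=0$. Thus $R^i\pi_*\mathcal O$ is locally free, with fibres $H^i(X_t,\mathcal O)=H^{0,i}(T_t)^G$.

**The line bundle deforms.** Take $H$ from Lemma 4.2(c), and extend its class to $h\in H^2(\mathcal X,\mathbb Z)$. Relation (1) and the degree $d=h^2\cdot F>0$ are topological, so they persist on $X_t$.

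Choose a real class $\beta\in(H^{2,0}\oplus H^{0,2})(T_t)^G$ such that $h-f_t^*\beta$ maps to zero in $H^2(X_t,\mathcal O)$. On any complex manifold, such a real class is represented by a closed $(1,1)$-form. So for every invariant $\xi$ of type $(m,m-2)$,
$$0=\int_{X_t}(h-f_t^*\beta)^3f_t^*\xi=-3d\int_{B_t}\beta\xi .$$
Hence $\beta=0$.

It follows that $h$ maps to zero in $H^2(\mathcal X,\mathcal O)$, so $h=c_1(\mathcal H)$ for some line bundle $\mathcal H$. Since $H^1(X_0,\mathcal O)=0$, we have $H_0\cong H$. Ampleness is an open condition, so (ii) holds.

**The torus does not move.** Equality holds in (2) at $t=0$, so $\ell_1,\ell_\theta\in A(\mathcal E_0)$. By Lemma 3.2, both classes stay of type $(1,1)$ on $T_t$. By Lemma 2.2, the complex structure on $\Lambda\otimes\mathbb R$ is constant. Taking the $G$-fixed section through $0\in T$ as origin, we get $\mathcal T=T\times\Delta$ and $\mathcal B=B\times\Delta$.

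Finally, each slope of $\mathcal E_0$ equals $\mu(\mathcal G_i|_{T_t})$ for one of the bundles $\mathcal G_i$ of Lemma 3.2. It is therefore a rational convex combination of slopes of $\mathcal E_t$. So $A(\mathcal E_0)\subset A(\mathcal E_t)$, which gives (iii). The last assertion follows from (ii), (iii) and (2). ∎

## 6. Deformations in the large

Distant fibres of a family are not known in advance to satisfy Hodge theory. We use the following substitute.

**Lemma 6.1.** *Let $q:Y\to\Delta$ be a proper surjection from a complex manifold, with connected fibres. Assume that $q$ is smooth over $\Delta^*=\Delta\setminus\{0\}$ and that $Y_0$ has simple normal crossing support. Put $Y^*=Y\setminus Y_0$.*

*Let $\gamma\in H^1(Y^*,\mathbb C)$ be represented by a closed holomorphic 1-form over some open disc $U\subset\Delta^*$. Then $\gamma$ is represented by a closed section of $\Omega^1_Y(\log Y_0)$. If instead $\gamma\in H^1(Y,\mathbb C)$, it is represented by a closed holomorphic 1-form on $Y$.*

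*Proof.* We claim that $R^1q_*\mathcal O_Y$ is torsion free. At a reduced fibre, this follows from the long exact sequence and $H^0(Y_t,\mathcal O)=\mathbb C$. At $0$, a base change $t\mapsto t^k$ followed by normalization makes the fibre reduced. By the trace, $\mathcal O_Y$ is a direct summand of the direct image of the new structure sheaf. This proves the claim.

Consider the map
$$H^1(Y^*,\mathbb C)=\mathbb H^1(Y,\Omega^\bullet_Y(\log Y_0))\to H^1(Y,\mathcal O)=H^0(\Delta,R^1q_*\mathcal O).$$
Its kernel consists of the classes of closed logarithmic 1-forms. The image of $\gamma$ vanishes over $U$, hence everywhere. For the last assertion, use $\Omega^\bullet_Y$ instead. ∎

**Proposition 6.2.** *If one fibre of a family $\pi:\mathcal X\to\Delta$ lies in $\mathcal F$, then all fibres do.*

*Proof.* Let $U\subset\Delta$ be an open disc over which the conclusions of Proposition 5.1 hold. Let $\Phi:\mathcal X_U\to B$ be the resulting map.

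Fix $t_1\in\Delta$. We show that $X_{t_1}\in\mathcal F$. We may shrink $U$, replace $\Delta$ by a simply connected subdomain containing $t_1$ and $U$, and make base changes ramified at $t_1$. None of these changes $X_{t_1}$.

**Step 1. The triple cover extends over $\Delta$.**

Let $v=(dz_1\wedge\dots\wedge dz_m)^{\otimes3}$. The ages $(a+2b)/3$ and $(2a+b)/3$ of the nontrivial elements of $G$ exceed $1$. By the Reid–Tai criterion, $v$ is holomorphic on $\widehat B$. So for $X\in\mathcal F$, the tensor $f^*v$ is a holomorphic section of $(\Omega^m_X)^{\otimes3}$.

It spans the space of such sections. Indeed, rational surfaces have no holomorphic covariant tensors of positive degree. So any section is $f^*v$ times a holomorphic function on $B$ minus a finite set, and such a function is constant.

Hence $\pi_*(\Omega^m_{\mathcal X/\Delta})^{\otimes3}$ is torsion free of rank one, and so it is free. Let $s$ be a generator. It does not vanish identically on any fibre. Over $U$, it is $\Phi^*v$ times a unit of $\mathcal O(U)$.

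The map $w\mapsto w^{\otimes3}$ is finite, so its image is analytic. The section $s$ lies in this image over $U$, hence everywhere. Let $Z$ be the normalization of
$$\{w\in\Omega^m_{\mathcal X/\Delta}:w^{\otimes3}=s\}.$$
Then $Z\to\mathcal X$ is a cyclic triple cover, étale where $s\neq0$.

Since $a\not\equiv b\pmod3$, the group $G$ acts faithfully on $dz_1\wedge\dots\wedge dz_m$. Thus $Z_U$ is the normalization of the main component of $\mathcal X_U\times_BT$. This identifies the deck group with $G$ and gives an equivariant map $\varphi:Z_U\to T$.

Shrink $\Delta$ slightly and take an equivariant projective resolution $Y\to Z$. The map $q:Y\to\Delta$ has connected fibres and finitely many critical values. Passing to a subdomain, we may assume that $t_1=0$, that $q$ is smooth over $\Delta^*$, and that $U\subset\Delta^*$. After further blow-ups, $Y_0$ has simple normal crossing support.

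After each base change below, we normalize and resolve equivariantly over $0$, and we replace $U$ by one of its lifts.

**Step 2. The map $\varphi$ extends to $Y^*$, with logarithmic differential.**

For $t\in U$, Lemma 4.2(b) gives $H^1(Y_t,\mathbb Q)=H^1(T,\mathbb Q)$. Apply the last assertion of Lemma 6.1 over the universal cover of $\Delta^*$, which is a disc. It shows that all parallel transports of the classes $\varphi^*dz_j$ are represented by holomorphic forms.

So the monodromy is an automorphism of the Hodge structure $H^1(T,\mathbb Q)$. It is quasi-unipotent, and $\operatorname{End}(T)_{\mathbb Q}$ is a division algebra because $T$ is simple. Hence the monodromy has finite order. After a base change it is trivial, and we have an exact sequence
$$0\to H^1(\Delta^*,\mathbb Q)\to H^1(Y^*,\mathbb Q)\to H^1(Y_t,\mathbb Q)\to0 .$$

Split this sequence $G$-equivariantly. Dually, we obtain an equivariant homomorphism $\rho:H_1(Y^*,\mathbb Z)\to\Lambda\otimes\mathbb Q$ extending $\varphi_*$. The source is generated by $H_1(Y_t,\mathbb Z)$ and one more loop. So after a further base change, $\rho$ takes values in $\Lambda$.

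By Lemma 6.1, there are closed logarithmic forms $\eta_1,\dots,\eta_m$ with periods $z_j\circ\rho$. Projecting to eigenspaces, we may assume that $G$ acts on $\eta_j$ by the same nontrivial character as on $dz_j$.

Over $U$, the form $\eta_j-\varphi^*dz_j$ is the differential of a holomorphic function. That function comes from $U$, so the difference is $G$-invariant, and hence zero. Integrating $(\eta_1,\dots,\eta_m)$ now extends $\varphi$ to an equivariant map $Y^*\to T$.

**Step 3. The forms $\eta_j$ have no poles.**

Call a component of $Y_0$ *main* if it is not exceptional over $Z$. The group $G$ permutes the main components transitively, so there are one or three of them. At a general point of each, $Y\to\mathcal X$ is a local isomorphism. We use the following fact.

(∗) *A closed logarithmic 1-form with zero residue along every main component is holomorphic.*

Indeed, its residues $r_E$ are constants with $\sum_E r_E[E]=0$ in $H^2(Y,\mathbb C)$. By the negativity lemma, the divisors exceptional over $Z$ have linearly independent classes. So all $r_E$ vanish.

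Suppose there are three main components. Each is then bimeromorphic to $X_0$, so it has $b_1=0$. Choose a nontrivial linear combination $\eta$ of $\eta_1$ and $\eta_2$ with zero residue along one of them. Since $a\geq2$, the form $\eta$ is a $G$-eigenform, so its residue vanishes along all three.

By (∗), $\eta$ is holomorphic. Its pull-back to a main component is an exact holomorphic form on a compact manifold, hence zero.

The closed form $\eta\wedge\eta_m$ is $G$-invariant. By the trace, it descends to a closed holomorphic 2-form $\psi$ on $\mathcal X\setminus X_0$. Near a general point of a main component, $\eta_m$ is a constant multiple of $dt/t$ plus a holomorphic form. So near a general point of $X_0$, the image of $\psi$ in $\Omega^2_{\mathcal X/\Delta}$ is holomorphic and vanishes on $X_0$. By Hartogs' theorem this holds along all of $X_0$.

The periods of $\psi|_{X_t}$ are independent of $t$ and tend to zero as $t\to0$. So they vanish. But for $t\in U$, the form $\psi|_{X_t}$ is a nonzero holomorphic 2-form on a manifold of class $\mathcal C$. Its cohomology class is nonzero, a contradiction.

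Thus there is exactly one main component. The residue of $\eta_j$ along it is $G$-invariant and also transforms by a nontrivial character, so it is zero. By (∗), every $\eta_j$ is holomorphic.

Hence $\varphi$ extends to $Y\to T$. It contracts the connected projective fibres of $Y\to Z$, so it descends to $Z$. Dividing by $G$ extends $\Phi$ to a holomorphic map $\mathcal X\to B$.

**Step 4. The line bundle extends.**

Put $\Psi=(\Phi,\pi):\mathcal X\to B\times\Delta$. This map is surjective with connected fibres, because that is true over $U$. The good fibres of all the maps $f_t$ form one family, over the complement of a proper analytic subset of $B\times\Delta$. So they are all rational surfaces.

Let $\Sigma$ be the union of the supports of the sheaves $R^i\Psi_*\mathcal O$ for $i>0$. It is analytic, it misses $B\times U$, and it meets each $B\times\{t\}$ in a finite set. Hence $\Sigma$ is discrete.

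Put $\mathcal X^\circ=\mathcal X\setminus\Psi^{-1}(\Sigma)$. Since $B\times\Delta$ is Cohen–Macaulay of dimension $m+1\ge4$,
$$H^2(\mathcal X^\circ,\mathcal O)=H^2((B\times\Delta)\setminus\Sigma,\mathcal O)=H^2(B,\mathcal O)\otimes\mathcal O(\Delta).$$
Restriction from this group to $H^2(\mathcal X_U,\mathcal O)$ is injective. So the class $c_1(\mathcal H)\in H^2(\mathcal X_U,\mathbb Z)=H^2(\mathcal X,\mathbb Z)$ maps to zero in $H^2(\mathcal X^\circ,\mathcal O)$. It is therefore the class of a line bundle $\mathcal H^\circ$ on $\mathcal X^\circ$. This bundle extends $\mathcal H$, because $H^1(\mathcal X_U,\mathcal O)=0$.

The sheaf $(\Psi_*\mathcal H^\circ)^{\vee\vee}$ has positive rank, and by (Q5) it extends coherently across $\Sigma$. Hence each $x\in\Sigma$ has a neighbourhood $V$ such that $\mathcal H^\circ$ has a nonzero meromorphic section on $\Psi^{-1}(V\setminus\{x\})$.

The set $\Psi^{-1}(x)$ is a proper analytic subset of a fibre of $\pi$, so it has codimension $\ge2$ in $\mathcal X$. By the Remmert–Stein theorem, the divisor of that section extends across it. So $\mathcal H^\circ$ extends to a line bundle on $\mathcal X$, again denoted $\mathcal H$.

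**Step 5. Conclusion.**

Let $F$ be a good fibre over $U$ on which $\mathcal H$ is ample. For $j\gg0$,
$$\operatorname{rk}f_{0*}H_0^j\ \ge\ \operatorname{rk}\Psi_*\mathcal H^j=\chi(F,\mathcal H^j).$$
So $H_0$ is $f_0$-big. By Proposition 5.1(iii), Lemma 3.3 and (2),
$$\ell_1,\ell_\theta\in A(\mathcal E_0)\subset A_{f_0}(H_0).$$
Thus $X_0\in\mathcal F$. ∎

## 7. Proof of the Theorem

Any two points of a connected complex space are joined by a chain of holomorphic discs. So Propositions 4.1 and 6.2 show that $\mathcal F$ is closed under $\approx$.

The class $\mathcal F$ contains the simply connected Kähler manifold $X_n$. Every member of $\mathcal F$ lies in class $\mathcal C$ by Lemma 4.2. Every member also maps onto $B=T/G$, which is not Moishezon. Hence no manifold $\approx$-equivalent to $X_n$ is Moishezon. ∎

**Remark.** The obstruction is holomorphic. If one uses $\tau_1,\dots,\tau_m$ as complex coordinates on $\Lambda\otimes\mathbb R$, the torus becomes $(\mathbb C/\mathbb Z[\zeta])^m$. Its quotient by $G$ is projective with $H^2(\mathcal O)=0$, so every topological line bundle on it is algebraic. Thus the orbifold $\mathbb P_B(\mathcal O\oplus L_1\oplus L_\theta)$, which $X_n$ resolves, is homeomorphic to a projective variety.
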